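\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\mathrm e}
\newcommand{\df}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\boldsymbol}
\newcommand{\mm}{{\bs m}}
\newcommand{\one}{{\bs 1}}
\newcommand{\tq}{\tilde q}
\newcommand{\tz}{\tilde z}
\newcommand{\F}{\mathcal F}
\newcommand{\I}{\mathcal I}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\VV}{\mathcal V}
\newcommand{\Lie}{\mathfrak L}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\Li}{Li}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{conj}{Conjecture}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
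\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title[Modularity at rationals of unbounded denominator]{Modularity of the Kashaev invariant at rationals of unbounded denominator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Zagier's modularity conjecture compares the values of the Kashaev invariant at $x$ and $\gamma x$, as $x\to\infty$ through rationals of bounded denominator. We study what happens without this restriction. For arborescent knots with long twists we prove an expansion which is uniform over all rationals, and in which Zagier's main term is followed by explicit exponentially smaller terms. For an infinite family of hyperbolic knots we deduce that the conjecture holds with no condition on the denominator. For another infinite family we show that the condition cannot be removed, and that the quotient appearing in the conjecture is unbounded near an irrational point.
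\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a knot and $x$ a rational number of denominator $N$. We denote by $J_K(x)$ the value at $q=\e(x):=\e^{2\pi ix}$ of the $N$-th colored Jones polynomial of $K$, normalized to be $1$ for the unknot. By \cite{MM}, $J_K(1/N)$ is the Kashaev invariant, whose growth is expected to be governed by the hyperbolic volume \cite{Kas}. Zagier \cite{Zag} observed that this should be one instance of a transformation law under the modular group.

\begin{conj}[Zagier]\label{conj}
Let $K$ be a hyperbolic knot with invariant trace field $F_K$. Let $\gamma\in\mathrm{SL}_2(\Z)$ with $\alpha:=\gamma(\infty)\in\Q$, and put $\hbar:=2\pi i/(x-\gamma^{-1}(\infty))$. Then for all $M\geq0$, as $x\to\infty$ through rationals of bounded denominator,
\begin{equation}\label{qmc}
\frac{J_K(\gamma x)}{J_K(x)}=\Big(\frac{2\pi}{\hbar}\Big)^{3/2}\e^{i\frac{\Vol(K)-i\cs(K)}{\hbar}}\,C_K(\alpha)\Big(\sum_{0\leq k<M}D_{K,k}(\alpha)\hbar^k+O(\hbar^M)\Big).
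\end{equation}
Here $D_{K,k}(\alpha)\in F_{K,\alpha}:=F_K(\e(\alpha))$, and $C_K(\alpha)$ is a product of rational powers of elements of $F_{K,\alpha}$.
\end{conj}

It is understood that $J_K(x)\neq0$. Bettin and Drappeau \cite[Theorem 1]{BD} proved the conjecture for the hyperbolic knots other than $7_2$ with at most seven crossings; see also \cite{GZ} for $4_1$, and \cite{Wh} for a closed manifold. At the points $1/N$, twist and double twist knots are treated in \cite{CZ,Mur}.

The condition on the denominator is a serious limitation. When $x$ is obtained by shifting the continued fraction of a typical rational, its denominator is much larger than $x$ itself, so that \eqref{qmc} cannot be iterated. For this reason the limit law of \cite[Theorem 4]{BD} is proved under two further hypotheses on
\[H_K(y):=\log|J_K(y)|-\log|J_K(1/y)|.\]
The first is that $H_K$ has a limit at every positive irrational. The second is that $H_K(1/x)-\frac{\Vol(K)}{2\pi}x-\frac32\log x$ is bounded. The first was suggested for $K=4_1$ by Zagier, and proved for this knot by Aistleitner and Borda \cite{AB} at irrationals with unbounded partial quotients. One is thus led to ask whether \eqref{qmc} holds as $x\to\infty$ through \emph{all} rationals. We show that the answer depends on the knot, and we give a formula which is uniform in both cases.

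We work with arborescent knots. Let $\Gamma$ be a finite rooted tree with vertex set $V$ and edge set $E\neq\emptyset$, and let $\bs n\in\Z^V$. Starting from the leaves, attach to each $v\in V$ a two-string tangle as follows. Stack, in any order, a twist with $n_v$ signed crossings and the tangles of the children of $v$, each turned by a right angle in the plane. If the braid closure of the tangle at the root is a knot, we call it a knot of type $(\Gamma,\bs n)$. The \emph{belt} $B_v$ is a circle around the two strands of the twist at $v$. When $\Gamma$ is a single edge we obtain the double twist knots $K(n_1,n_2)$; for example, $K(2,-2)=4_1$.

For such a knot, $J_K(x)$ is a finite sum over a vector $\bs z$ of roots of unity, indexed by $V\cup E$. We write $\nu_x(\phi)$ for the same sum with a function $\phi(\bs z)$ inserted; see \eqref{nu}. We put
\begin{equation}\label{defJN}
\phi_\mm:=\prod_{v\in V}\big((qz_v)^{m_v}-z_v^{-m_v}\big),\qquad J_{K,\mm}(x):=\nu_x(\phi_\mm),\qquad
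\NN_K(x):=\sup_{\bs k\in\Z^{V\cup E}}\frac{|\nu_x(\bs z^{\bs k})|}{10^{\sum|k_i|}} .
\end{equation}
These are $1$-periodic in $x$, and $J_{K,\one}=J_K$. Up to a root of unity, $J_{K,\mm}$ is the Kashaev invariant of $K$ together with its belts, where $B_v$ carries the representation of dimension $m_v$. The quantity $\NN_K$ measures the size of the descendants of $J_K$, in the terminology of \cite{GK}. It is not a sum of absolute values, so it retains the cancellation in the state sum.

\begin{theorem}\label{th1}
For every tree $\Gamma$ there exist $n_0,\rho,\delta>0$ with the following property. Let $K$ be a knot of type $(\Gamma,\bs n)$ with all $|n_v|\geq n_0$, and let $\gamma,\alpha,\hbar$ be as above. Then $K$ is hyperbolic, and for all sufficiently large $x\in\Q$,
\begin{equation}\label{main}
J_K(\gamma x)=\sum_{\substack{\mm\in\Z^V\\1\leq m_v<\rho|n_v|}}J_{K,\mm}(x)\,\Psi_\mm(\hbar)+O\big(\NN_K(x)\,\e^{(\Vol(K)-\delta)/|\hbar|}\big).
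\end{equation}
The lower bound for $x$ and the implied constant depend only on $K$ and $\gamma$. The functions $\Psi_\mm$ depend only on $K$ and $\alpha$, and have asymptotic expansions
\begin{equation}\label{psi}
\Psi_\mm(\hbar)\sim\Big(\frac{2\pi}\hbar\Big)^{3/2}\e^{i\VV_\mm/\hbar}\sum_{k\geq0}b_{\mm,k}\hbar^k
\end{equation}
with the following properties.
\begin{enumerate}
\item $\VV_\one=\Vol(K)-i\cs(K)$, and for some $\vartheta_\mm\in[0.9,1.1]$,
\[\Re\VV_\mm=\Vol(K)-2\pi^2\vartheta_\mm\sum_{v}\deg(v)\frac{m_v^2-1}{n_v^2}.\]
\item $b_{\one,k}=C_K(\alpha)D_{K,k}(\alpha)$, where $C_K(\alpha)^{8\den(\alpha)}$ and all $D_{K,k}(\alpha)$ lie in $F_{K,\alpha}$.
\item If $\alpha\in\Z$, then $b_{\mm,0}\neq0$.
\end{enumerate}
\end{theorem}

\begin{remark}
The term $\mm$ corresponds to a hyperbolic structure on $S^3\smallsetminus K$ with cone angle $2\pi m_v$ along $B_v$. Exponentially small corrections attached to non-geometric parabolic representations are predicted by the refined modularity conjecture of Garoufalidis and Zagier \cite{GZ}. Formula \eqref{main} establishes their presence, to a fixed exponential precision, and identifies their coefficients.
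\end{remark}

\begin{cor}\label{cor}
For $K$ as in Theorem~\ref{th1}, there is $\eta=\eta(K,\gamma)>0$ such that \eqref{qmc} holds uniformly for $\den(x)\leq\eta\sqrt x$ and $J_K(x)\neq0$.
\end{cor}

By Theorem~\ref{th1}, the question of uniformity is about the size of $J_K(x)$ compared with its descendants. For one family we can control this ratio at all rationals, and the condition on the denominator disappears.

\begin{theorem}\label{th2}
Let $K=K(n,-n)$ with $n$ even and sufficiently large. Then $J_K$ does not vanish on $\Q$, and Conjecture~\ref{conj} holds as $x\to\infty$ through all rationals. The implied constant in \eqref{qmc} depends only on $K$, $\gamma$ and $M$.
\end{theorem}

In general, however, the uniform version of the conjecture is false.

\begin{theorem}\label{th3}
There is an even integer $M>0$ such that, for every sufficiently large integer $P$, the hyperbolic knot $K=K(5MP^2,3MP^2)$ has the following property. There are a constant $C$ and rationals $x_k$, converging to an irrational number, with $\den(x_k)\leq C^k$ and $J_K(x_k)\neq0$, such that
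\[\Big|\frac{J_K(-1/x)}{J_K(x)}\Big|\geq2^k\qquad\text{for }x=x_k+m,\quad m\in\Z,\quad m\geq C,\quad k\geq Cm .\]
\end{theorem}

Taking $k$ to be a large multiple of $m$, we see that for these knots \eqref{qmc} already fails in a range $\den(x)\leq\e^{O(x)}$, and by an exponential factor. Fixing $m$ instead, we see that $H_K$ is unbounded near a positive irrational. Thus both hypotheses of \cite[Theorem 4]{BD} fail for infinitely many hyperbolic knots.

\begin{remark}
Theorem~\ref{th3} contradicts neither Conjecture~\ref{conj} as stated nor the limit law conjectured in \cite{BD}. We do not prove Conjecture~\ref{conj} for all hyperbolic knots. Our method needs long twists, so it also leaves open whether \eqref{qmc} is uniform for a small knot such as $5_2$.
\end{remark}

\subsection{Outline of the paper and sketch of the proofs}
The starting point is the reciprocity formula of Bettin and Drappeau for the $q$-Pochhammer symbol \cite[\S2]{BD}. We need it with a complex argument, and we derive it from the variant of Faddeev's function attached to $\gamma$ (cf.\ \cite{Dim}). In Section~\ref{s2} this gives an exact expression for $J_K(\gamma x)$ as the value of $\nu_x$ on a smooth function. To estimate such a value by $\NN_K(x)$, the function has to be holomorphic. We achieve this by subtracting terms annihilated by $\nu_x$, which we find using a Koszul complex, as in H\"ormander's approach to the corona problem \cite{Ho2}.

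Theorem~\ref{th1} is then proved in Section~\ref{s3} by the saddle point method near the complete structure on the complement of the knot and its belts. This geometric picture is the one used for the volume conjecture in \cite{Mur,WY}, and recently for long Dehn fillings in \cite{Shen,MWYY}. The Galois-theoretic argument follows \cite{BD,DG}. Theorem~\ref{th2} is deduced in Section~\ref{s4} by writing $J_K$ as a sum of squares.

Theorem~\ref{th3} is proved in Section~\ref{s5}. There the partial quotients are comparable with the number of twists, and the reciprocity formula is governed by a theta series. This series has a non-degenerate zero. We choose the partial quotients one at a time near that zero, each correcting the error left by the previous ones. The scheme is inspired by the blenders of Bonatti and D\'iaz \cite{BoDi}.

\section*{Notation}
We write $(q)_l=\prod_{i=1}^l(1-q^i)$ and $\I=V\cup E$. The Lobachevsky function is $\Lambda(\theta)=-\int_0^\theta\log|2\sin t|\,\df t$; we continue it analytically near $(0,\pi)$. The Bernoulli polynomials are denoted by $\mathsf B_k$. The Chern--Simons invariant $\cs(K)$ is defined modulo $\pi^2$, and stands above for a suitable real representative. Its sign depends on the orientation of $S^3$, which is matched once and for all with the convention for $q$.

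\section{A reciprocity formula for arborescent knots}\label{s2}

\subsection{The state sum}
Let $q=\e(x)$ have order $N$. Put $w=qz+1/z$ and $w_j=q^{j+1}+q^{-j}$, so that $w_j=w_{N-1-j}$ and
\[\Delta:=\prod_{0\leq j<N}(w-w_j)=z^{-N}(1-z^N)^2 .\]
An element $f\in\C[w]/(\Delta)$ is determined by the values of $f$ and $\partial_zf$ at the $N$-th roots of unity. By the residue theorem,
\begin{equation}\label{trace}
\mathsf t(f):=\frac12\sum_{z^N=1}z\partial_z\big((qz-z^{-1})f\big)
\end{equation}
is $N^2$ times the coefficient of $w^{N-1}$ in $f\bmod\Delta$. For $0\leq l<N$, let
\[Q_l(z):=\frac1{(q)_l^2}\prod_{0\leq i<l}(w-w_i)=\frac{z^{-l}}{(q)_l^2}\prod_{i=1-l}^l(1-q^iz).\]
Define $\tau$, to first order at $z=q^j$ for $0\leq j<N$, by
\begin{equation}\label{tau}
\tau(q^j)=(-1)^jq^{j(j+1)/2},\qquad (z\partial_z\log\tau)(q^j)=j-\tfrac{N-1}2 .
\end{equation}
For a smooth function $\phi$ on $(S^1)^\I$ we set
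\begin{equation}\label{nu}
\nu_x(\phi):=q^\kappa\sum_{z_i^N=1\ (i\in\I)}\ \prod_{v\in V}\big(\tfrac12z_v\partial_{z_v}\big)\big[\phi\,\mathcal S_q\big](\bs z),\qquad
\mathcal S_q:=\prod_v\tau(z_v)^{n_v}\prod_{e=vv'}q^{l_e^2}Q_{l_e}(z_v)Q_{l_e}(z_{v'}),
\end{equation}
where $z_e=q^{l_e}$ with $0\leq l_e<N$, and $\kappa$ is given by the next lemma.

\begin{lemma}\label{lstate}
We have $\tau\in\C[w]/(\Delta)$. There is $\kappa\in\Z$, independent of $x$, such that $J_K(x)=\nu_x(\phi_\one)$.
\end{lemma}

\begin{proof}
We use the Kauffman bracket with $q=A^4$. The strands are colored by the Jones--Wenzl projector on $n=N-1$ strings, which is regular at our root of unity. The skein space of colored two-string tangles has a basis $P_0,\dots,P_n$, where $P_l$ is the crossingless diagram with $l$ caps and $l$ cups.

For generic $q$, stacking is diagonal in the fusion channels $2j$, $0\leq j\leq n$, with the following eigenvalues \cite{KL}. The belt, multiplied by $-A^2$, acts by $w_j$. A crossing of the sign which we count as positive acts by $\theta^{-1}(-1)^jq^{j(j+1)/2}$, where $\theta=(-1)^nA^{n^2+2n}$ is the framing factor. Finally, inserting $l$ cups carries the trivalent vertex $(n-l,n-l,2j)$ to $(n,n,2j)$. So $P_l$ acts by the quotient of the corresponding theta nets, which is
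\[\prod_{n-l<i\leq n}\frac{w_j-w_i}{A^2(A^{2i}-A^{-2i})^2}.\]

Specializing to our root of unity, the skein algebra becomes $\C[w]/(\Delta)$, and $P_l=A^{2l^2}Q_l$. The crossing is a polynomial in $w$ whose coefficients are continuous in $A$. Let $j'=n-j\neq j$, and replace $q$ by $q\e^h$. The channels $2j$ and $2j'$ then correspond to the points $z=q^j$ and $z=q^{-1-j'}$, whose ratio is $\e^{hN}$, while the ratio of the eigenvalues is $\e^{hN(j-j')/2}$. Letting $h\to0$ gives the logarithmic derivative in \eqref{tau}. If $j=j'$, then $\partial_zw=0$ and the derivative vanishes. Hence the crossing is $\theta^{-1}\tau$.

Rotation by a right angle sends $P_l$ to $P_{n-l}$ and exchanges the two closures of a tangle. One of the normalized closures is evaluation at $w_0$, that is, the coefficient of $P_0$. So the normalized braid closure is the coefficient of $P_n$. This equals $\mathsf t/\varpi$ with $\varpi=(-A^2)^{1-N}$, since $\prod_{i=1}^n(A^{2i}-A^{-2i})^2=(-1)^nN^2$.

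The product $P_kP_l$ has degree less than $n$ if $k+l<n$. Since $w_i=w_{n-i}$, it equals $P_n$ if $k+l=n$, and it is divisible by $\Delta$ if $k+l>n$. Therefore the rotation of $f$ is $\varpi^{-1}\sum_l\mathsf t(fP_l)P_l$.

By induction on the tree, $J_K(x)$ is the sum in \eqref{nu} with $\phi=\phi_\one$, multiplied by $\theta^{-\mathrm{wr}-\sum n_v}\varpi^{-|V|}$, where $\mathrm{wr}$ is the writhe. The exponent of $\theta$ is even, $\theta^2=\varpi^{-1}$, and $\varpi^2=q$. So this factor is $\varpi^{k}$ for a fixed integer $k$. For $N=2$ we have $\varpi=\pm i$, the sum is rational, and $J_K(1/2)$ is an odd integer. Hence $k$ is even.
\end{proof}

Since $\mathcal S_q$ is invariant under $z_v\mapsto1/(qz_v)$, the functional $\nu_x$ vanishes on every function which is invariant under one of these involutions.

\subsection{Faddeev's function}
Let $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ with $c\geq1$. Until the end of Section~\ref{s3} we write
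\[X=cx+d,\qquad Y=\frac X{\pi c}=\frac{2i}\hbar,\qquad q=\e(\gamma x)=\e\Big(\frac ac-\frac1{cX}\Big),\qquad\tq=\e(x),\qquad\zeta=\e(\alpha),\]
and we assume that $X$ is large. A tilde marks the objects attached to $\tq$. The orders of $q$ and $\tq$ satisfy $N=X\tilde N$. Implied constants may depend on $K$ and $\gamma$, but not on $x$.

Faddeev's function (see \cite[Appendix A]{AK}) is given, after an affine change of variable, by
\begin{equation}\label{fad}
\log S_1(\lambda)=\int_{\R+i0}\frac{\e^{(1-2\lambda)u}}{2u\sinh u\,(\e^{2u/X}-1)}\,\df u\qquad(-1/X<\Re\lambda<1).
\end{equation}
It extends meromorphically to $\C$, and satisfies
\begin{gather}
S_1(\lambda+\tfrac1X)=(1-\e(-\lambda-\tfrac1X))S_1(\lambda),\qquad S_1(\lambda+1)=(1-\e(-X\lambda))S_1(\lambda),\label{fe1}\\
S_1(\lambda)S_1(1-\tfrac1X-\lambda)=\e\big(\tfrac1{24}(X+\tfrac1X)-\tfrac X2(\lambda-\tfrac12+\tfrac1{2X})^2\big).\label{fe2}
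\end{gather}
By \eqref{fe1} we have $S_1(1-1/X)=XS_1(0)$, so that
\begin{equation}\label{s0}
S_1(0)^2=iX^{-1}\e\big(-\tfrac1{12}(X+\tfrac1X)\big).
\end{equation}
Let
\[\Lie(\lambda):=\int_{\R+i0}\frac{\e^{(1-2\lambda)u}\,\df u}{4u^2\sinh u}=\frac{\Li_2(\e(-\lambda))}{2\pi i}=-\frac{\Lambda(\pi\lambda)}\pi-\frac{\pi i}2\mathsf B_2(\lambda).\]
Expanding the integrand of \eqref{fad} in powers of $u/X$ gives, for fixed $\theta$ and locally uniformly in $0<\Re\lambda<1$,
\begin{equation}\label{fexp}
\log S_1\Big(\lambda+\frac{\theta-1}X\Big)\sim\sum_{k\geq0}\frac{\mathsf B_k(\theta)}{k!}X^{1-k}\Lie^{(k)}(\lambda).
\end{equation}
We also need an estimate up to the ends of the strip. Suppose that $-0.9/X\leq\Re\lambda\leq1-0.1/X$ and $\Im\lambda\ll1/X$, and let $\lambda'$ be the nearest point of $[0,1]$. The integrands of $\log S_1(\lambda)$ and $X\Lie(\lambda')$ differ by $O(1/|u|)$ for $1\leq|u|\leq X$, and each contributes $O(1)$ for $|u|>X$. Hence
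\begin{equation}\label{fbd}
\log|S_1(\lambda)|=-\tfrac X\pi\Lambda(\pi\Re\lambda)+O(\log X).
\end{equation}
Any constants in $(0,1)$ may replace $0.9$ and $0.1$. Both arguments also apply to complex $X$ with $|\Im X|\leq1$.

Let $\mathbb A=\C\times\Z/c\Z$. For $p=(\lambda,s)$ and $p'=(\lambda',s')$ in $\mathbb A$, put
\[\langle p,p'\rangle=\e\Big(\frac{dss'-X\lambda\lambda'}c\Big),\qquad T=(1/X,a),\qquad U=(1,1),\qquad p^*=U-T-p,\]
\[z=z(p)=\langle p,T\rangle=\e\Big(\frac{s-\lambda}c\Big),\qquad\tz=\tz(p)=\langle p,U\rangle=\e\Big(\frac{ds-X\lambda}c\Big).\]
Then $\langle T,T\rangle=q$, $\langle T,U\rangle=1$ and $\langle U,U\rangle=\tq^{-1}$. The kernels of $z$ and $\tz$ are $\Z U$ and $\Z T$. The involution $p\mapsto p^*$ sends $z$ to $1/(qz)$ and $\tz$ to $1/(\tq\tz)$. Define
\[S(p):=\prod_{g=1}^cS_1\Big(\frac{\lambda+r_g+(g-c)/X}c\Big),\qquad r_g\equiv-s-ag\pmod c,\quad0\leq r_g<c.\]
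Translation by $T$ shifts $g$ by one. Translation by $U$ changes only the factor with $r_g=0$. Thus \eqref{fe1} gives
\begin{equation}\label{fe}
S(p+T)=(1-qz)S(p),\qquad S(p+U)=(1-\tz)S(p).
\end{equation}
Let $G(p):=S(p)S(p^*)/(S(0)S(0^*))$. Then
\begin{equation}\label{feG}
G(p^*)=G(p),\qquad G(p+T)=-qzG(p),\qquad G(p+U)=-\tz G(p).
\end{equation}
Pair the factor $g$ of $S(p)$ with the factor $c+1-g$ of $S(p^*)$. Then \eqref{fe2} determines the dependence of $G$ on $\lambda$, and \eqref{feG} its dependence on $s$. We find
\begin{equation}\label{G}
G(p)=(-1)^s\e\Big(\frac{ds(s-1)+s-X\lambda(\lambda-1)-\lambda}{2c}\Big),\qquad G(p+p')=G(p)G(p')\langle p,p'\rangle .
\end{equation}

\subsection{The reciprocity formula}
For $p,\ell\in\mathbb A$ and $\bs p\in\mathbb A^\I$, let
\[\mathcal Q(p,\ell):=\frac{S(0)^2S(p+\ell)}{\langle p,\ell\rangle S(\ell)^2S(p-\ell)},\qquad
\F(\bs p):=X^{|V|}\Big(\frac q{\tq}\Big)^{\kappa}\prod_vG(p_v)^{n_v}\prod_{e=vv'}\langle p_e,p_e\rangle\mathcal Q(p_v,p_e)\mathcal Q(p_{v'},p_e).\]
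By \eqref{G}, $\mathcal Q(p,\ell)$ is $S(p+\ell)S(p^*+\ell)/G(p)$ times a function of $\ell$. So $\F$ is invariant under each $p_v\mapsto p_v^*$.

Fix smooth functions $\psi_i$ on $\R$, $i\in\I$, which increase from $0$ to $1$ on an interval and are constant on either side of it. This interval is $[-0.55,-0.45]$ if $i\in V$, and $[-0.3,-0.2]$ if $i\in E$. For $I\subset\I$, put
\[\chi_I(\bs p):=\prod_{i\in I}\psi_i'(X\Re\lambda_i)\prod_{i\notin I}\big(\psi_i(X\Re\lambda_i)-\psi_i(X\Re\lambda_i-X)\big).\]
The translates of $\chi_\emptyset$ by $(\Z U)^\I$ sum to $1$.

Define $\F_I$ by modifying $\F$ as follows. For each vertex $v\in I$, replace every denominator $S(p_v-p_e)$ by $S(p_v-p_e+U)$, and divide by $1-\tz_v$. For each edge $e\in I$, replace $S(p_e)$ by $S(p_e+U)$. On the support of $\chi_I$, the arguments of $S$ in the numerator of $\F_I$ have real part at least $-0.85/X$. Those in the denominator have real part at most $1-0.15/X$. Also $|1-\tz_v|\gg1$ for $v\in I$. Hence $\F_I$ is holomorphic near this support.

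For a function $g$ on $\mathbb A^\I$ supported on bounded real parts, and $\bs u\in(\C^*)^\I$, let
\[\Sigma[g](\bs u):=\sum_{\tz(p_i)=u_i\ (i\in\I)}g(\bs p).\]
We regard functions of $\bs z$ as functions of $\bs p$ through $z_i=z(p_i)$.

\begin{lemma}\label{lrec}
For every $\phi$ of class $C^{|V|}$ on $(S^1)^\I$, we have $\nu_{\gamma x}(\phi)=\nu_x\big(\Sigma[\chi_\emptyset\F\phi]\big)$.
\end{lemma}

\begin{proof}
Consider a point of $\mathbb A$ with $-1/X<\lambda<1$ and $z^N=\tz^{\tilde N}=1$. It can be written as $jT-JU$ with $0\leq J<\tilde N$. Then $0\leq j<N$, $z=q^j$ and $\tz=\tq^J$.

Let $\ell=lT-LU$ be such a point. By \eqref{fe}, for any $p$,
\[(q)_l=\frac{S(lT)}{S(0)}=\frac{S(\ell)}{S(0)}(\tq)_L,\qquad
\prod_{i=1-l}^l(1-q^iz)=\frac{S(p+lT)}{S(p-lT)}=\frac{S(p+\ell)}{S(p-\ell)}\prod_{i=1-L}^L(1-\tq^i\tz).\]
Moreover $z^l=\langle p,\ell\rangle\tz^L$ and $q^{l^2}=\langle\ell,\ell\rangle\tq^{L^2}$. In particular $Q_l(z)=\mathcal Q(p,\ell)\tilde Q_L(\tz)$.

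Next, $\tau(z)=G(p)\tilde\tau(\tz)$ to first order at $p=jT-JU$. The values agree by \eqref{feG}. For the derivatives, note that $z\partial_z=X\tz\partial_{\tz}$. By \eqref{G}, the logarithmic derivative of the right-hand side is
\[(j-XJ)-\tfrac{X-1}2+X\big(J-\tfrac{\tilde N-1}2\big)=j-\tfrac{N-1}2 .\]
It remains to insert the partition of unity into \eqref{nu}, and to group the points $\bs p$ according to $\tz$ instead of $z$.
\end{proof}

\subsection{Passing to holomorphic functions}
Let $\Omega=\{\bs u:1/100<|u_i|<100\}$, and put $\omega_I:=\Sigma[\chi_I\F_I\phi_\one]$, a smooth function on $\overline\Omega$.

\begin{lemma}\label{lhol}
For every Laurent polynomial $g$,
\[J_K(\gamma x)-\nu_x(g)\ll\NN_K(x)\Big(\sup_\Omega|\omega_\emptyset-g|+\sum_{I\neq\emptyset}\sup_\Omega|\omega_I|\Big).\]
\end{lemma}

\begin{proof}
Let $U_i$ denote $U$ in the $i$-th variable. By \eqref{fe} and \eqref{feG}, for $i\notin I$ we have
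\[\F_I(\bs p)=B_{I,i}\,\F_{I\cup i}(\bs p),\qquad\F_I(\bs p+U_i)=A_{I,i}\,\F_{I\cup i}(\bs p),\]
where $A_{I,i}$ and $B_{I,i}$ are fixed Laurent polynomials in $\tq$ and the $u_j=\tz_j$. Let $R_i$ be the substitution $u_i\mapsto\tq u_i$, and put $\delta_{I,i}f:=B_{I,i}f-R_i(A_{I,i}f)$. As functions of $\bs p$,
\begin{equation}\label{diff}
\frac{\delta_{I,i}f}{\F_I}(\bs p)=\frac f{\F_{I\cup i}}(\bs p)-\frac f{\F_{I\cup i}}(\bs p-U_i).
\end{equation}

We claim that
\begin{equation}\label{ward}
\nu_x(\delta_{\emptyset,i}f)=0\qquad\text{for all smooth }f .
\end{equation}
It suffices to check that $B_{\emptyset,i}\mathcal S_{\tq}=A_{\emptyset,i}R_i^{-1}\mathcal S_{\tq}$ at roots of unity, to first order in each vertex variable. For a vertex,
\[B_{\emptyset,v}=(1-u_v)\prod_{e\ni v}\Big(1-\frac{u_v}{u_e}\Big),\qquad A_{\emptyset,v}=(-u_v)^{n_v}(1-u_v)\prod_{e\ni v}\frac{1-u_vu_e}{u_e}.\]
We have $(1-\tq^{-L}u)\tilde Q_L(u)=\tq^{-L}(1-\tq^Lu)\tilde Q_L(u/\tq)$ identically. Also $\tilde\tau(u)=-u\tilde\tau(u/\tq)$ to first order at the roots $u\neq1$. At $u_v=1$ both sides of the required identity vanish to second order. For an edge,
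\[B_{\emptyset,e}=(1-u_e)^4,\qquad A_{\emptyset,e}=\frac{u_e^2}{\tq}\prod_{v\in e}\frac{(1-u_vu_e)(1-\tq u_v/u_e)}{u_v}.\]
If $u_e=\tq^L$ with $1\leq L<\tilde N$, then $A_{\emptyset,e}/B_{\emptyset,e}$ is the quotient of the terms of $\mathcal S_{\tq}$ with indices $L$ and $L-1$. If $L=0$, the left-hand side is zero and the right-hand side is divisible by $(1-u_v^{\tilde N})^2$. This proves \eqref{ward}.

Call an \emph{$r$-chain} a family $\beta=(\beta_I)$ of differential forms on $\Omega$ which is alternating in the ordered $r$-tuple $I$. Put $(\delta\beta)_I=\sum_{i\notin I}\delta_{I,i}\beta_{(i,I)}$. The operator $\delta$ commutes with $\bar\partial$ and is bounded on $L^2(\Omega)$ uniformly in $x$. By \eqref{diff}, $\delta^2=0$.

Differentiating the cutoff gives $\bar u_i\partial_{\bar u_i}\omega_I=\frac c{4\pi i}\delta_{I,i}\omega_{I\cup i}$ for $i\notin I$. Hence the $r$-chains
\[\alpha^r_I:=\omega_I\bigwedge_{j\in I}\frac c{4\pi i}\frac{\df\bar u_j}{\bar u_j}\]
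satisfy $\bar\partial\alpha^r=\delta\alpha^{r+1}$.

On a bounded pseudoconvex domain, a smooth $\bar\partial$-closed $(0,r)$-form in $L^2$, with $r\geq1$, has a smooth $\bar\partial$-primitive whose $L^2$ norm is at most a constant times its own \cite{Ho1}. Start from $\beta^{|\I|+1}=0$. By descending induction we find $r$-chains $\beta^r$, $r\geq1$, with
\[\bar\partial\beta^r=\alpha^r-\delta\beta^{r+1},\qquad\|\beta^r\|_{L^2}\ll\sum_{I\neq\emptyset}\sup_\Omega|\omega_I|.\]
Indeed, at each step the right-hand side is closed because $\delta^2=0$.

For the same reason, $f:=\omega_\emptyset-\delta\beta^1-g$ is holomorphic on $\Omega$. Lemma~\ref{lrec} and \eqref{ward} give $J_K(\gamma x)-\nu_x(g)=\nu_x(f)$. The Laurent coefficients of $f$ are $O(20^{-\sum|k_i|}\|f\|_{L^2})$, and the lemma follows from \eqref{defJN}.
\end{proof}

\section{Proof of Theorem~\ref{th1}}\label{s3}

We use the variables $\xi_v=\pi(\lambda_v-\frac12)$, $\varphi_e=\pi\lambda_e$ and $\xi_e=\varphi_e-\frac\pi4$. Put
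\[h(\varphi,\xi)=2\Lambda(\varphi)+\Lambda(\tfrac\pi2-\varphi+\xi)+\Lambda(\tfrac\pi2-\varphi-\xi),\qquad W(\bs\xi)=\sum_e\sum_{v\in e}h(\varphi_e,\xi_v).\]
For real arguments,
\begin{equation}\label{dh}
\partial_\xi h=\log\Big|\frac{\cos(\varphi+\xi)}{\cos(\varphi-\xi)}\Big|,\qquad\partial_\varphi h=\log\Big|\frac{\cos^2\xi}{\sin^2\varphi}-1\Big| .
\end{equation}
For $0<\varphi<\pi/2$, the function $h$ therefore decreases with $|\xi|\in[0,\pi/2]$, down to $h(\varphi,\pi/2)=0$. It is odd in $\varphi$ and $\pi$-periodic in both variables. It follows that, modulo $\pi$, $W$ attains its maximum $W_0:=8|E|\Lambda(\pi/4)$ on $\R^\I$ only at $\bs\xi=0$. Near this point,
\begin{equation}\label{taylor}
W(\bs\xi)=W_0-\sum_v\deg(v)\xi_v^2-4\sum_e\xi_e^2+O(|\bs\xi|^3).
\end{equation}
For $\mm\in\R^V$, let
\[W_\mm(\bs\xi):=W(\bs\xi)-i\sum_v(n_v\xi_v^2+2\pi m_v\xi_v)+i\pi^2\Big(\sum_v\Big(\frac{n_v}4-m_v\Big)-2\kappa\Big).\]

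\begin{lemma}\label{lF}
\textup{(i)} On the support of $\chi_I$, if $\Im\bs\lambda\ll1/X$, then $\F_I\ll X^{O(1)}\e^{YW(\Re\bs\xi)}$.

\textup{(ii)} Uniformly for $|\xi_i|\leq1/4$, we have
\[\F(\bs p)\sim X^{|V|-2|E|}\,\e^{YW_{\bs0}(\bs\xi)}\,\mathcal D(\bs p)\Big(1+\sum_{k\geq1}\mathcal R_k(\bs z)\hbar^k\Big).\]
Here $\mathcal D$ is holomorphic, zero-free and independent of $X$. The functions $\mathcal D^{2c}$ and $\mathcal R_k$ belong to $\Q(\zeta)(\bs z)$.
\end{lemma}

\begin{proof}
For (i), use \eqref{fe} to move the arguments in the numerator down, and those in the denominator up, into the range $-0.9/X\leq\Re\lambda\leq1-0.1/X$. This only introduces bounded factors in the numerator. Then apply \eqref{fbd} and the distribution relation $\sum_{0\leq r<c}\Lie(\frac{\lambda+r}c)=\frac1c\Lie(\lambda)$.

For (ii), \eqref{fexp} gives
\[S(p)\sim\e^{X\Lie(\lambda)/c}\prod_{g=1}^c(1-\zeta^gz)^{g/c-1/2}\,(1+\cdots),\]
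where the dots are a series in $\hbar$ over $\Q(\zeta)(z)$. For $S(0)^2$, we use \eqref{s0} for the factor $g=c$. The exponential part of $\mathcal Q(p_v,p_e)$ is then $\exp(Yh(\varphi_e,\xi_v)+\pi iX\lambda_e^2/c)$. For each edge, the two quadratic terms cancel against $\langle p_e,p_e\rangle$. The remaining terms of $W_{\bs0}$ come from \eqref{G} and from $\tq^{-\kappa}$.
\end{proof}

Multiplication by $\prod\tz_v^{m_v}$ changes $W_{\bs0}$ into $W_\mm$, and $\mathcal D$ into $\mathcal D_\mm:=\mathcal D\,\e(d\sum m_vs_v/c)$.

By \eqref{taylor}, we can fix $\eps=\eps(\Gamma)\in(0,1/12)$ such that, for $|\xi_i|\leq3\eps$, the real part of the Hessian of $W$ is at most $-\mathrm{Id}$ and
\begin{equation}\label{Wbd}
\Re W(\bs\xi)\leq W_0-\tfrac12|\Re\bs\xi|^2+O_\Gamma(|\Im\bs\xi|^2).
\end{equation}
We shall choose $\rho$ small and then $n_0$ large, both in terms of $\Gamma$ only. Let $\mathcal B$ be the real box $|\xi_v+\frac\pi{2X}|\leq\eps$, $|\xi_e|\leq\eps$, and put
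\[I_\mm:=\Big(\frac Xc\Big)^{|\I|}\sum_{\bs s\bmod c}\int_{\mathcal B}\F\,\phi_\one\prod_v\tz_v^{m_v}\,\df\bs\lambda,\qquad\Psi_\mm:=(-1)^{|V|}I_\mm .\]

\subsection{Separating the main terms}

\begin{lemma}\label{lsep}
There is $\delta=\delta(\Gamma,\rho)>0$ such that
\[J_K(\gamma x)=\sum_{1\leq m_v<\rho|n_v|}J_{K,\mm}(x)\Psi_\mm+O\big(\NN_K(x)\e^{Y(W_0-\delta)}\big).\]
\end{lemma}

\begin{proof}
Call a quantity \emph{negligible} if it is $O(\e^{Y(W_0-\delta)})$, uniformly on $\Omega$, for some $\delta(\Gamma,\rho)>0$. By Lemma~\ref{lF}(i), the $\omega_I$ with $I\neq\emptyset$ are negligible. So is the contribution to $\omega_\emptyset$ of the points whose real part lies outside $\mathcal B$.

The sum over the remaining points is, by the residue theorem and up to negligible terms,
\[\Big(\frac Xc\Big)^{|\I|}\sum_{\bs s}\oint\F\,\phi_\one\prod_i\frac{\df\lambda_i}{1-\tz_i/u_i}.\]
Here each variable runs over a rectangle around the corresponding side of $\mathcal B$. The vertical sides are moved by $O(1/X)$ so that $|1-\tz_i/u_i|\gg1$. The horizontal sides are $\Im\xi_e=\pm\eta$ and $\Im\xi_v=\pm\eta/|n_v|$, for a small $\eta>0$. On and inside these rectangles, \eqref{Wbd} gives
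\[\Re W_{\bs0}\leq W_0-\tfrac14|\Re\bs\xi|^2+O_\Gamma(\eta^2).\]
So the vertical sides are negligible if $\eta$ is small.

On the horizontal sides we expand the kernel as a geometric series. Taking the orientation into account, the lower side gives $\sum_{m\geq0}(\tz_i/u_i)^m$ and the upper side gives $\sum_{m<0}(\tz_i/u_i)^m$. We keep the terms with $m_e=0$ and $|m_v|<\rho|n_v|$. Since $|\tz_i|=\e^{2\pi Y\Im\xi_i}$, each remainder is $O(\e^{-2\pi\rho\eta Y})$. Its contribution is negligible if $\eta$ is small compared with $\rho$. In the terms we have kept, we move the contours back to the real axis, again with a negligible error. Thus $\omega_\emptyset-g$ is negligible, where
\[g(\bs u)=\sum_{|m_v|<\rho|n_v|}I_\mm\prod_vu_v^{-m_v}.\]

The substitution $p_v\mapsto p_v^*$ preserves $\F$ and $\mathcal B$, and changes the sign of $\phi_\one$. Therefore
\begin{equation}\label{odd}
\text{replacing $m_v$ by $-m_v$ multiplies $I_\mm$ by $-\tq^{m_v}$.}
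\end{equation}
In particular the terms with some $m_v=0$ vanish, and $g=\sum_{m_v\geq1}\Psi_\mm\tilde\phi_\mm$. We conclude by Lemma~\ref{lhol}.
\end{proof}

\subsection{The saddle points}
By \eqref{dh}, near $0$ the equation $\partial W/\partial\xi_e=0$, for $e=vv'$, reads
\begin{equation}\label{edge}
\cot^2\varphi_e=1+\tan^2\xi_v+\tan^2\xi_{v'} .
\end{equation}
We solve it for $\varphi_e$, and put
\[L_{e,v}:=-\partial_\xi h(\varphi_e,\xi_v)=2\operatorname{artanh}(\tan\varphi_e\tan\xi_v).\]
Then $\sum_{e\ni v}L_{e,v}=2\xi_vg_v$, where $g_v=\deg(v)+O_\Gamma(|\bs\xi|^2)$ is holomorphic. The other critical point equations of $W_\mm$ are
\begin{equation}\label{vertex}
\sum_{e\ni v}L_{e,v}+2in_v\xi_v=-2\pi im_v,\qquad\text{that is,}\qquad\xi_v=\frac{-\pi im_v}{g_v+in_v}.
\end{equation}
For real $\mm$ with $|m_v|\leq\rho|n_v|$, the right-hand side is a contraction of the polydisc $|\xi_v|\leq4\rho$. Let $\bs\xi^\mm$ be the resulting critical point, and set $\VV_\mm:=2W_\mm(\bs\xi^\mm)$. We have $\Re\VV_{\bs0}=2W_0$ and
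\begin{equation}\label{dV}
\frac{\partial\Re\VV_\mm}{\partial m_v}=4\pi\Im\xi_v^\mm=-4\pi^2\deg(v)\frac{m_v}{n_v^2}\big(1+O_\Gamma(\rho+n_0^{-1})\big).
\end{equation}

In $I_\mm$ we translate $\mathcal B$ by $i\Im\bs\xi^\mm$. We have $n_v\Im\xi^\mm_v\ll_\Gamma\rho$. So on the region swept by the boundary of $\mathcal B$, \eqref{Wbd} gives $\Re W_\mm\leq W_0-\eps^2/3+O_\Gamma(\rho)$, whereas $\Re W_\mm(\bs\xi^\mm)=W_0+O_\Gamma(\rho^2)$. On the translated box, $\Re W_\mm$ is strictly concave and has a non-degenerate maximum at $\bs\xi^\mm$.

Laplace's method now gives \eqref{psi}. The power of $X$ is
\[|\I|+|V|-2|E|-\tfrac12|\I|=\tfrac32(|V|-|E|)=\tfrac32.\]
If $c=1$ there is a single $\bs s$. The leading coefficient is then non-zero, because $\phi_\one$ tends to a non-zero multiple of $\prod_v\sin2\xi_v^\mm\neq0$. This proves (3).

By \eqref{dV}, $\Re\VV_\one=2W_0+O_\Gamma(n_0^{-2})$. Also $1/|\hbar|=Y/2$. So \eqref{main} and (1) follow, for $n_0$ large, from Lemma~\ref{lsep}, \eqref{dV} and the next lemma.

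\begin{lemma}\label{lgeo}
The knot $K$ is hyperbolic, $\VV_\one=\Vol(K)-i\cs(K)$, and $\cos2\xi_v^\one\in F_K$ for all $v$.
\end{lemma}

\begin{proof}
Let $\mathcal M$ be the complement of $K$ and its belts. For a given $\Gamma$ there are finitely many such manifolds, since full twists inside a belt do not change $\mathcal M$. The belt $B_v$ bounds $\deg(v)$ discs, each meeting $K$ twice, which separate the subtrees adjacent to $v$. These discs cut $\mathcal M$ into one block for each edge $e=vv'$.

The plane of the diagram exhibits a block as the double of a truncated tetrahedron with its six edges removed. Two opposite edges correspond to $B_v$ and $B_{v'}$, and the other four to strands of $K$. So $\mathcal M$ is a fundamental shadow link complement, as in \cite[\S2.4]{WY}. Its complete structure consists of $2|E|$ regular ideal octahedra, and has volume $2W_0$. Its Chern--Simons invariant is $\frac{\pi^2}2\sum n_v$ modulo $\pi^2$. Indeed, it vanishes when there are no twists, and each half twist along a thrice-punctured sphere changes it by $\pi^2/2$; see \cite[Theorem 2.4]{MR} and \cite[\S2.4]{WY}.

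For small real $\xi_v>0$, give the edges corresponding to $B_v$ the dihedral angle $2\xi_v$, and keep the other angles equal to $0$. The Gram matrix $\mathsf G$ of a tetrahedron has $\mathsf G_{13}=-\cos2\xi_v$, $\mathsf G_{24}=-\cos2\xi_{v'}$, and all other off-diagonal entries $-1$. The length $L$ of the edge for $B_v$ satisfies $\cosh L=-(\mathsf G^{-1})_{24}/(\mathsf G^{-1})_{22}$. With $\varphi_e$ as in \eqref{edge}, this gives
\[\tanh^2\frac L2=\frac{\sin^2\xi_v\cos^2\xi_{v'}}{1-\sin^2\xi_v\sin^2\xi_{v'}}=\tan^2\varphi_e\tan^2\xi_v,\qquad\text{so that}\qquad L=L_{e,v}.\]

The doubles glue to a deformation of the complete structure in which the cusp of $K$ stays complete. The longitude of $B_v$ goes once around the edges. Its meridian runs along them, and each half twist adds a rotation by $2\xi_v$. For one of the two orientations of $S^3$, which does not depend on $K$ or $v$, their logarithmic holonomies are therefore
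\[\mathsf u_v=-4i\xi_v,\qquad\mathsf v_v=\sum_{e\ni v}L_{e,v}+2in_v\xi_v=-\frac{\partial W_{\bs0}}{\partial\xi_v}.\]
By analytic continuation, these formulae hold for all small complex $\xi_v$. For $\mm=\one$, \eqref{vertex} is Thurston's equation $\mathsf v_v=-2\pi i$ for filling the belts along their meridians. Hence $K$ is hyperbolic and $B_v$ is a geodesic of complex length $4i\xi_v^\one$. Its trace $\pm2\cos2\xi_v^\one$ lies in the trace field, which for a knot equals $F_K$ \cite{NR}.

Finally, let $\Phi$ be defined by $\partial\Phi/\partial\mathsf u_v=\mathsf v_v/2$ and $\Phi(0)=0$, so that $\Phi=2i(W_{\bs0}(\bs\xi)-W_{\bs0}(0))$. By Neumann--Zagier \cite{NZ} and Yoshida \cite{Yo}, the filling changes the complex volume, modulo $i\pi^2$, by
\[\frac\Phi i-\frac1{4i}\sum_v\mathsf u_v\mathsf v_v-\frac\pi2\sum_v4i\xi_v=2\big(W_{\bs0}(\bs\xi)-W_{\bs0}(0)\big)-4\pi i\sum_v\xi_v\qquad(\bs\xi=\bs\xi^\one).\]
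The complex volume of $\mathcal M$ is $2W_{\bs0}(0)$ modulo $i\pi^2$. So that of $K$ is $\VV_\one$.
\end{proof}

\subsection{Arithmetic of the coefficients}
It remains to prove (2). Let $\mm\in\{\pm1\}^V$ and $Z_i:=z_i^c=\e(-\lambda_i)$. With respect to the variables $\log Z_i$, the derivatives of $2iW_\mm$ of order at least two lie in $\Q(\bs Z)$. The logarithmic derivatives of $\mathcal D_\mm$ lie in $\Q(\zeta)(\bs z)$. None of them depends on $\mm$. Let $\bs Z^\mm$ be the value of $\bs Z$ at $\bs\xi^\mm$. Laplace's method gives, up to an eighth root of unity independent of $k$,
\begin{equation}\label{bk}
b_{\mm,k}=\mathfrak D(\bs Z^\mm)^{-1/2}\sum_{\bs z^c=\bs Z^\mm}\mathcal D_\mm(\bs z)\mathcal A_k(\bs z).
\end{equation}
Here $\mathfrak D\in\Q(\bs Z)$ is the Hessian determinant, and $\mathcal A_k\in\Q(\zeta)(\bs z)$ does not depend on $\mm$. We have indexed the classes $\bs s$ by $\bs z$.

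By \eqref{fe} and \eqref{feG}, translation by $T$ in the $i$-th variable multiplies $\F$ by an element of $\Q(q,\bs z)$, and it fixes $\tz_i$. Let $X\to\infty$ at the critical point. We find that
\begin{equation}\label{ratio}
\mathcal D_\mm(\dots,\zeta z_i,\dots)=\varrho_i(\bs z)\mathcal D_\mm(\bs z)\qquad(\bs z^c=\bs Z^\mm),
\end{equation}
where $\varrho_i\in\Q(\zeta)(\bs z)$ does not depend on $\mm$.

Exponentiating \eqref{vertex} gives
\[\prod_{e\ni v}\frac{1-Z_eZ_v}{Z_e-Z_v}=(-Z_v)^{-n_v}.\]
At $\bs Z^\one$ we have $Z_v^2\neq1$, so each factor is a non-constant M\"obius function of $Z_e$. Starting from the leaves, these equations therefore determine the $Z_e$ from the $Z_v$. They are unchanged when a $Z_v$ is inverted. Moreover $Z_v+Z_v^{-1}=-2\cos2\xi_v\in F_K$ by Lemma~\ref{lgeo}. Hence $\bs Z^\one$ is algebraic, and every $\sigma\in\mathrm{Gal}(\overline\Q/F_{K,\alpha})$ sends it to $\bs Z^\mm$ for some $\mm\in\{\pm1\}^V$.

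By \eqref{ratio}, the quotient $\sigma(\mathcal D_\one(\bs z))/\mathcal D_\mm(\sigma\bs z)$ does not depend on $\bs z$. By Lemma~\ref{lF}(ii), it is a $2c$-th root of unity. By \eqref{odd}, the sequences $(b_{\mm,k})_k$ and $(b_{\one,k})_k$ also differ by a $2c$-th root of unity. So \eqref{bk} shows that $\sigma$ multiplies all the $b_{\one,k}$ by one and the same $8c$-th root of unity. We take for $C_K(\alpha)$ the first non-zero $b_{\one,k}$, or $1$ if there is none. This proves (2), and completes the proof of Theorem~\ref{th1}.\qed

\begin{proof}[Proof of Corollary~\ref{cor}]
We have $J_{K,\mm}\ll\NN_K$. So Theorem~\ref{th1} gives, for some $\delta'=\delta'(K)>0$,
\begin{equation}\label{simple}
\frac{J_K(\gamma x)}{J_K(x)}=\Psi_\one(\hbar)+O\Big(\frac{\NN_K(x)}{|J_K(x)|}\,\e^{(\Vol(K)-\delta')/|\hbar|}\Big).
\end{equation}
Since $|(\tq)_L(\tq)_{\tilde N-1-L}|=\tilde N$, estimating \eqref{nu} trivially gives $\NN_K(x)\leq\e^{O(\tilde N)}$. The same bound holds for each conjugate of the non-zero algebraic integer $J_K(x)$. Hence $|J_K(x)|\geq\e^{-O(\tilde N^2)}$, and the corollary follows.
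\end{proof}

\section{Proof of Theorem~\ref{th2}}\label{s4}

By \eqref{simple}, it suffices to show that $J_K(x)\neq0$ and $\NN_K(x)\leq|J_K(x)|$ for all $x\in\Q$. In this section $q=\e(x)=A^4$, as in Lemma~\ref{lstate}.

Put $y=A^{-2}w$. The numbers $y_j=A^{-2}w_j$ lie in $[-2,2]$. The $P_l=A^{2l^2}Q_l$ are polynomials in $y$ with real coefficients, and
\begin{equation}\label{rec}
yP_l=y_lP_l+(A^{2l+2}-A^{-2l-2})^2P_{l+1},
\end{equation}
where the last term is absent for $l=N-1$. By \eqref{trace}, $\mathsf t(f)=\frac12A^2\sum_j(yf+(y^2-4)\partial_yf)(y_j)$, so the functional $A^{-2}\mathsf t$ is real.

At the roots of unity, $|\tau|=1$, $z\partial_z\log\tau$ is real, and $z\partial_zy$ is purely imaginary. Hence conjugating the coefficients of $\tau$, as a polynomial in $y$, gives $\tau^{-1}$.

Let $\bs c(f):=(A^{-2}\mathsf t(fP_l))_{0\leq l<N}\in\C^N$. Then $\bs c(\tau^{-n})=\overline{\bs c(\tau^n)}$, and so
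\[J_K(x)=q^{\kappa+1}\sum_lc_l(\tau^n)c_l(\tau^{-n})=q^{\kappa+1}\|\bs c(\tau^n)\|_2^2 .\]
This is non-zero, because $\tau P_{N-1}=P_{N-1}$ and $\mathsf t(P_{N-1})\neq0$.

In computing $\nu_x(z_1^{k_1}z_2^{k_2}z_e^k)$, we may replace each $z_v^{k_v}$ by its anti-invariant part under $z_v\mapsto1/(qz_v)$. This part is zero if $k_v=0$. Otherwise it is $\frac12(qz_v-1/z_v)\,\mathsf U_{|k_v|-1}(y)$ times a constant of modulus one, where $\mathsf U_0=1$, $\mathsf U_1=y$ and $\mathsf U_{k+1}=y\mathsf U_k-\mathsf U_{k-1}$.

By \eqref{rec}, $\|\bs c(yf)\|_2\leq6\|\bs c(f)\|_2$. By induction, $\|\bs c(\mathsf U_kf)\|_2\leq7^k\|\bs c(f)\|_2$. Since $|z_e|=1$, the Cauchy--Schwarz inequality gives
\[|\nu_x(z_1^{k_1}z_2^{k_2}z_e^k)|\leq7^{|k_1|+|k_2|}\|\bs c(\tau^n)\|_2^2=7^{|k_1|+|k_2|}|J_K(x)|,\]
as required.\qed

\section{Proof of Theorem~\ref{th3}}\label{s5}

Let $M$ be a large even integer, and let $P$ be large in terms of $M$. Put
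\[r=MP,\qquad(a_1,a_2)=(5P,3P),\qquad n_i=a_ir,\qquad\eps_i=a_i/r,\qquad K=K(n_1,n_2).\]
Thus $\eps_1=5/M$ and $\eps_2=3/M$. We call an integer $b$ \emph{admissible} if $b=rs$ with $(s,30P)=1$ and $s/r\in[\frac13,2]$. We then put
\[\omega(b)=(\theta,\sigma):=\big(s/r,\ \overline{30P}/s\big)\in[\tfrac13,2]\times\R/\Z,\]
where the bar denotes the inverse modulo the denominator. We have $\sigma\equiv-\bar s/(30P)+1/(30Ps)$. By the bound for Kloosterman sums, the points $(s/Q,\bar s/Q)$ with $(s,Q)=1$ become equidistributed modulo $1$ as $Q\to\infty$ (see \cite{Shp}). So the points $\omega(b)$ become dense in $[\frac13,2]\times\R/\Z$ as $P\to\infty$.

\subsection{Transfer operators}
Let $x\in[-4/r^2,0]$. We use the coordinates
\[z_i=\e\Big(-\frac{1+x}2-\frac{t_i}r\Big)\quad(i=1,2),\qquad z_e=\e(-\lambda),\qquad\varsigma=r^2x.\]
In these coordinates, the involution $z_i\mapsto1/(\e(x)z_i)$ is $t_i\mapsto-t_i$. Moreover $\phi_\mm$ is $4\prod_i\sin(2\pi m_it_i/r)$ times a factor of modulus one depending only on $x$ and $\mm$.

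Let $\mathcal C$ be the Banach space of $C^4$ functions $\phi(t_1,t_2,\lambda,\varsigma)$ on $\R^2\times\R/\Z\times[-4,0]$ for which
\[\|\phi\|:=\max_{|\beta|\leq4}\sup\,(1+|t|)^{-8}|\partial^\beta\phi|<\infty .\]
If $\phi$ is $r$-periodic in $t_1$ and $t_2$ and $x$ is rational, then $\nu_x(\phi)$ is defined by restricting $\phi$ to $\varsigma=r^2x$.

Let $b$ be admissible, $X=b+x$ and $x'=-1/X\in[-4/r^2,0]$. We apply Lemma~\ref{lrec} at the point $X$, with $\gamma=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Since $b$ is even, the points occurring in $\Sigma$ have coordinates, relative to $x'$,
\[t_i'=\frac{rj_i+t_i}X,\qquad\lambda'=\frac{l+\lambda}X\qquad(j_1,j_2,l\in\Z).\]
By \eqref{G}, $G^{n_i}$ is $\e(-n_i(j_i+t_i/r)^2/(2X))$ times a function of $X$.

Let $\Phi_X(t',\lambda')$ be the product of $\chi_\emptyset$ and the edge factor of $\F$, divided by its value at $t'=0$, $\lambda'=\frac14$. Let
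\[g_i(k)=\sum_{j\bmod2s}\e\Big(\frac{-a_ij^2+kj}{2s}\Big),\qquad c_b=\frac2{\sqrt b}\prod_{i=1,2}\frac{\sqrt{-1}}{\pi\eps_ig_i(1)}.\]
Taking $P$ odd or even makes a difference to these Gauss sums, so we first treat odd $P$; even $P$ is dealt with at the end of the proof. Then $a_i$ and $s$ are odd. The substitution $j\mapsto j+s$ shows that $g_i(k)=0$ for even $k$. For odd $k$, completing the square modulo $s$ gives
\begin{equation}\label{gauss}
g_i(k)=g_i(1)\,\e\Big(\frac{\overline{a_i}}s\cdot\frac{k^2-1}8\Big),\qquad|g_i(1)|=2\sqrt s .
\end{equation}
Note that $\overline{a_1}/s\equiv6\sigma$ and $\overline{a_2}/s\equiv10\sigma$.

We define $\LL_b\phi$ to be the part which is odd in both $t_1$ and $t_2$ of
\begin{equation}\label{Lb}
c_b\sum_{j_1,j_2,l}\Phi_X(t',\lambda')\,\phi(t',\lambda',r^2x')\prod_i\e\Big(-\frac{n_i(j_i+t_i/r)^2}{2X}\Big).
\end{equation}
This function is $r$-periodic in $t_1$ and $t_2$. Recall that $\nu_x$ vanishes on functions which are even in some $t_i$. So Lemma~\ref{lrec} gives, for periodic $\phi$,
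\begin{equation}\label{transfer}
\nu_{x'}(\phi)=C(b,x)\,\nu_x(\LL_b\phi),
\end{equation}
where $C(b,x)\neq0$ does not depend on $\phi$.

To describe the limit of $\LL_b$, consider the tempered distribution
\[\Theta_{\theta,\sigma}[\psi]:=\sum_{k\text{ odd}}\e\Big(\sigma\frac{k^2-1}8\Big)\int_\R\psi(t)\e^{-\pi\theta t^2}\e(-kt/2)\,\df t .\]
For $\omega=(\theta,\sigma)$, put
\[\ell_\omega(\phi):=(\Theta_{\theta,6\sigma}\otimes\Theta_{\theta,10\sigma})\big[t_1t_2\,\phi(t_1,t_2,\tfrac14,-\tfrac1\theta)\big],\qquad
\LL_\omega\phi(t):=\ell_\omega\Big(\phi(t',\cdot)\prod_i\frac{\sin(2\pi\eps_it_it_i')}{2\pi\eps_it_i'}\Big).\]
In the last expression $\ell_\omega$ acts on the variable $t'$. Both $\ell_\omega$ and $\LL_\omega$ depend continuously on $\omega$ in norm. We write $\Pi$ for the function $t_1t_2\in\mathcal C$.

\begin{lemma}\label{llim}
Let $M$ be fixed and $P\to\infty$.

\textup{(i)} We have $\|\LL_b-\LL_{\omega(b)}\|\to0$, uniformly for admissible $b$.

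\textup{(ii)} Suppose that $s/r\leq\frac12$. Then for large $P$ the functional $\mu(\phi):=\partial_{t_1}\partial_{t_2}\LL_b\phi(\frac r2,\frac r2,0,0)$ satisfies $\|\mu\|\ll1$ and $|\mu(\Pi)|\gg1$, with absolute constants.
\end{lemma}

\begin{proof}
Put $t_3'=r(\lambda'-\frac14)$. We claim that
\begin{equation}\label{schw}
\Phi_X-\exp\big(-\pi\theta(t_1'^2+t_2'^2+4t_3'^2)\big)\longrightarrow0
\end{equation}
in the Schwartz space of the variables $t_1',t_2',t_3'$, together with the derivatives in $\varsigma$. In a small fixed neighbourhood of $\bs\xi=0$, this follows from Lemma~\ref{lF}(ii), \eqref{taylor} and Cauchy's estimates. Outside it, Lemma~\ref{lF}(i) shows that $\Phi_X$ is exponentially small in $X$. So are its derivatives, by Cauchy's estimates on discs of radius $1/(100X)$. Here we apply Lemma~\ref{lF} only to the edge factor, which does not involve $\bs n$, and we use its validity for $|\Im X|\leq1$.

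By periodicity we may assume $|t_i|\leq r$. With $y_i=j_i/s$, we have
\[t_i'=\frac bXy_i+\frac{t_i}X,\qquad
\frac{n_i(j_i+t_i/r)^2}{2X}=\frac{a_ij_i^2}{2s}+\frac bX\eps_it_iy_i+\Big(\frac{a_it_i^2}{2rX}-\frac{a_isx}{2X}y_i^2\Big).\]
We sum over $j_1$ and $j_2$ by Poisson's formula, in the form
\begin{equation}\label{poisson}
\sum_{j\in\Z}\e\Big(-\frac{a_ij^2}{2s}\Big)\psi\Big(\frac js\Big)=\frac12\sum_{k\in\Z}g_i(k)\,\widehat\psi\Big(\frac k2\Big).
\end{equation}

Let $\|\phi\|\leq1$, and apply to \eqref{Lb} a derivative of order at most $4$ in $(t,\lambda,\varsigma)$. If some derivative falls on $\phi$, it produces a factor $O(r^{-2})$. Since $c_b\ll r^{-2}$, and the sum has effective length $r^3$ by \eqref{schw}, these terms contribute $O(1/r)$.

To all other terms we apply \eqref{poisson}. The factor $\e(-\frac bX\eps_it_iy_i)$ only translates the Fourier transform. We integrate by parts twice in each $y_i$, which is allowed since $\phi\in C^4$. This shows that the sums over $k_1,k_2$ converge absolutely and that the total is $O(1)$, uniformly in $t$. Thus all derivatives of $\LL_b\phi$ of order at most $4$ are $O(1)$. The same is true of $\LL_{\omega(b)}\phi$. In view of the weight in the norm, it remains to prove convergence for bounded $t$.

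For bounded $t$, the tails of the sums over $k_1,k_2$ are uniformly small, so we may pass to the limit term by term. The last bracket in the phase tends to $0$. The sum over $l$ is a Riemann sum, which gives $\sqrt b/2$ times the value at $\lambda'=\frac14$. By \eqref{gauss}, the sums over $j_1$ and $j_2$ give $\frac12g_1(1)\Theta_{\theta,6\sigma}$ and $\frac12g_2(1)\Theta_{\theta,10\sigma}$. Taking odd parts replaces $\e(-\eps_it_iy_i)$ by $-\sqrt{-1}\sin(2\pi\eps_it_iy_i)$. This proves (i).

For (ii), we repeat the argument near $t_i=r/2$, with $j_i+\frac12$ in place of $j_i$. In \eqref{poisson}, $g_i(k)$ is then replaced by $g_i(k-a_i)$ times a factor of modulus one. Hence
\[\mu(\phi)=(\Theta'_1\otimes\Theta'_2)[t_1t_2\,\phi(t_1,t_2,\tfrac14,-\tfrac1\theta)]+o(\|\phi\|),\]
where $\Theta_i'$ is defined like $\Theta_{\theta,\sigma}$, but with a sum over even $k$ and with some coefficients of modulus one. With $u=\pi/(4\theta)$,
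\begin{equation}\label{moment}
\int_\R t^2\e^{-\pi\theta t^2}\e(-kt/2)\,\df t=\frac{(1-2uk^2)\e^{-uk^2}}{2\pi\theta^{3/2}} .
\end{equation}
Here $u\geq\pi/2$, so the term $k=0$ is more than ten times the sum of the moduli of the others. This proves (ii).
\end{proof}

\begin{lemma}\label{lzero}
There is $\omega_0\in(\frac13,2)\times\R/\Z$ at which $\omega\mapsto\ell_\omega(\Pi)\in\C$ vanishes with non-zero Jacobian. Moreover $\ell_{\omega_0}(t_2^2\Pi)=0$ and $\beta:=\ell_{\omega_0}(t_1^2\Pi)\neq0$.
\end{lemma}

\begin{proof}
We have $\ell_\omega(\Pi)=\Theta_{\theta,6\sigma}[t^2]\,\Theta_{\theta,10\sigma}[t^2]$. By \eqref{moment}, $\Theta_{\theta,\sigma}[t^2]$ is a positive function of $\theta$ times
\[F(u,\sigma)=1-2u-(18u-1)\e^{-8u}\e(\sigma)+\sum_{k\geq5\text{ odd}}(1-2uk^2)\e^{-u(k^2-1)}\e\Big(\sigma\frac{k^2-1}8\Big).\]
For $u\in[\frac12,\frac23]$, the last sum and its two partial derivatives are less than $0.01$ in modulus, while $(18u-1)\e^{-8u}\in[0.05,0.15]$.

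The function $F(u,\frac12)$ is real. It is positive at $u=\frac12$ and negative at $u=\frac23$, and its derivative is less than $-1$. So it has a simple zero $u_0$ in this interval. At that point $\partial_\sigma F$ is purely imaginary and non-zero. Also $\Im F(u_0,\frac56)\neq0$.

We take $\omega_0=(\pi/(4u_0),\frac1{12})$. All the assertions follow, since $\Theta_{\theta,\sigma}[t^4]=-\frac1\pi\partial_\theta\Theta_{\theta,\sigma}[t^2]$.
\end{proof}

\subsection{Choosing the partial quotients}
In this subsection, implied constants are absolute. For $P$ large, Lemma~\ref{llim} and the density of the $\omega(b)$ show that for every $\omega$ there is an admissible $b$ with $\|\LL_b-\LL_\omega\|\leq M^{-4}$. Expanding the sines, we get for this $b$
\begin{equation}\label{expand}
\LL_b\phi=\ell_\omega(\phi)\,\Pi-\frac{2\pi^2}{3M^2}\big(25\,\ell_\omega(t_1^2\phi)\,t_1^2+9\,\ell_\omega(t_2^2\phi)\,t_2^2\big)\Pi+O(M^{-4}\|\phi\|).
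\end{equation}

Let $f_0:=\prod_i\frac r{2\pi}\sin(2\pi t_i/r)$, which tends to $\Pi$ in $\mathcal C$ as $P\to\infty$. We construct admissible $b_1,b_2,\dots$ such that the functions
\[f_j:=M^{3/2}\LL_{b_j}f_{j-1}\]
all satisfy $\|f_j-\Pi\|\leq M^{-1/3}$.

Suppose that $f_{j-1}$ has been constructed. By Lemma~\ref{lzero} and a winding number argument, there is $\omega_j=\omega_0+O(M^{-1/3})$ with
\begin{equation}\label{choice}
\ell_{\omega_j}(f_{j-1})=M^{-3/2}.
\end{equation}
Choose $b_j$ so that \eqref{expand} holds with $\omega=\omega_j$. Then
\begin{equation}\label{fj}
f_j=\Pi-M^{-1/2}\Big(\frac{50\pi^2}3\beta\,t_1^2\Pi+O(M^{-1/3})\Big).
\end{equation}
For $M$ large, this completes the induction. Substituting \eqref{fj} into \eqref{choice} at the next step, and using $\beta\neq0$, we also obtain
\begin{equation}\label{lower}
|\ell_{\omega_j}(\Pi)|\asymp M^{-1/2}\qquad(j\geq2).
\end{equation}

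Fix an admissible $b_*$ as in Lemma~\ref{llim}(ii), with associated functional $\mu$. For $k\geq1$, let
\[x_k:=-\cfrac1{b_1-\cfrac1{\ \ddots\ -\cfrac1{b_k-1/b_*}}}\,.\]
All the $b_j$ lie in $[3,2r^2]$. So $x_k$ converges to an irrational number, and $\den(x_k)\leq(2r^2)^{k+1}$.

Fix $k$, and define $\mu_k=\mu$ and $\mu_{j-1}=\mu_j\circ\LL_{b_j}$. At $x=0$, the functional $\nu_0$ is a non-zero multiple of $\partial_{t_1}\partial_{t_2}$ at $(\frac r2,\frac r2,0,0)$. So by \eqref{transfer}, $\mu_0$ is a non-zero multiple of $\nu_{x_k}$ on periodic functions. By Lemma~\ref{llim}(ii),
\begin{equation}\label{small}
|\mu_0(f_0)|=M^{-3k/2}|\mu(f_k)|\asymp M^{-3k/2}.
\end{equation}
In particular $J_K(x_k)\neq0$.

We now show that $\mu_0$ itself is much larger than this. Suppose that $\|\mu_j\|\leq M^{3/4}|\mu_j(\Pi)|$, as is the case for $j=k$. Then \eqref{expand} gives
\begin{equation}\label{cone}
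\mu_{j-1}=\mu_j(\Pi)\big(\ell_{\omega_j}+O(M^{-5/4})\big).
\end{equation}
If $j\geq2$, then \eqref{lower} shows that $|\mu_{j-1}(\Pi)|\asymp M^{-1/2}|\mu_j(\Pi)|$, and that the supposition holds for $j-1$. By descending induction it holds for $j=1$, and $|\mu_1(\Pi)|\gg M^{-k}$. Applying \eqref{cone} once more, we find
\begin{equation}\label{large}
|\mu_0(t_1^2\Pi)|\asymp\|\mu_0\|\gg M^{-k}.
\end{equation}

\subsection{Conclusion}
The functions $\phi_{(1,1)}$ and $\phi_{(2,1)}$ are multiples of $f_0$ and $2\cos(2\pi t_1/r)f_0$, by constants of the same modulus. As $P\to\infty$,
\[r^2\big(2-2\cos(2\pi t_1/r)\big)f_0\longrightarrow4\pi^2t_1^2\Pi\qquad\text{in }\mathcal C.\]
We now fix a large $P$, and allow constants to depend on $K$. The norm of $\bs z^{\bs k}$ in $\mathcal C$ grows polynomially in $\bs k$. So \eqref{small} and \eqref{large} give, for large $k$,
\begin{equation}\label{final}
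\NN_K(x_k)\ll|J_{K,(2,1)}(x_k)|,\qquad0\neq J_K(x_k)\ll3^{-k}|J_{K,(2,1)}(x_k)| .
\end{equation}

Apply Theorem~\ref{th1} at $x=x_k+m$, with $\gamma x=-1/x$. Since $n_1/n_2=5/3$, part (1) shows that $\Re\VV_{(2,1)}>\Re\VV_\mm$ for all $\mm\notin\{(1,1),(2,1)\}$. For large $P$, it also shows that $\Re\VV_{(2,1)}>\max(0,\Vol(K)-\delta)$. By part (3) and the first bound in \eqref{final},
\[J_K(-1/x)-J_K(x)\Psi_\one=(1+o(1))\,J_{K,(2,1)}(x)\Psi_{(2,1)}\qquad(m\to\infty),\]
uniformly for large $k$. For large $m$ we have $|\Psi_{(2,1)}|\geq1$ and $|\Psi_\one|\leq\e^{O(m)}$. So the second bound in \eqref{final} gives, for some $c_0>0$,
\[|J_K(-1/x)/J_K(x)|\geq c_03^k-\e^{O(m)}.\]
This proves the theorem for odd $P$.

Finally, let $P$ be even. The parity of $P$ was used only to evaluate the Gauss sums, and we restore it by making $b$ vary in a slightly different set. Keep $r$, $n_i$ and $\eps_i$, but now call $b=rs$ admissible if $(s,30P)=1$ and $s/r\in[\frac13,2]$, and put $\omega(b)=(s/r,\overline{30P}/s)$ as before. Since $a_i$ is even, $g_i(k)$ now vanishes for odd $k$, and completing the square gives
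\[g_i(2k)=g_i(0)\,\e\big(\overline{2a_i}\,k^2/s\big),\qquad|g_i(0)|=2\sqrt s,\qquad\overline{2a_1}/s\equiv3\sigma,\qquad\overline{2a_2}/s\equiv5\sigma .\]
So Lemma~\ref{llim}(i) holds with $g_i(0)$ in place of $g_i(1)$, and with $\Theta_{\theta,6\sigma}\otimes\Theta_{\theta,10\sigma}$ replaced by $\Theta^0_{\theta,3\sigma}\otimes\Theta^0_{\theta,5\sigma}$, where
\[\Theta^0_{\theta,\sigma}[\psi]:=\sum_{k\in\Z}\e(\sigma k^2)\int_\R\psi(t)\e^{-\pi\theta t^2}\e(-kt)\,\df t .\]
Its proof applies equally if $[\frac13,2]$ is enlarged to $[\frac13,\theta_1]$ for an absolute constant $\theta_1$. In Lemma~\ref{llim}(ii) the sum now runs over odd $k$. The coefficients of $k$ and $-k$ are equal, by the symmetry $j+\frac12\mapsto-(j+\frac12)$. So the terms $k=\pm1$ dominate in \eqref{moment}, and the conclusion is unchanged.

It remains to find a substitute for Lemma~\ref{lzero}. Let $\vartheta(\tau)=\sum_k\e^{\pi i\tau k^2}$ and $\tau=2\sigma+i/\theta$. By \eqref{moment}, $\Theta^0_{\theta,\sigma}[t^2]$ is a positive function of $\theta$ times
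\[F^0(\tau)=\vartheta(\tau)+2i\Im(\tau)\vartheta'(\tau).\]
Put $\vartheta_2(\tau)=\sum_{k\text{ odd}}\e^{\pi i\tau k^2/4}$ and $\tau'=-1/(\tau-1)$. Jacobi's transformation reads $\vartheta(\tau)=\sqrt{-i\tau'}\,\vartheta_2(\tau')$. Writing $\tau'=\xi+iy$, we get
\[\frac{F^0(\tau)}{\sqrt{-i\tau'}}=\Big(1+\frac{2iy}{\overline{\tau'}}\Big)\big(\vartheta_2(\tau')+2iy\,\vartheta_2'(\tau')\big).\]
The last bracket is a non-vanishing factor times $F(\pi y/4,\xi)$, with $F$ as in Lemma~\ref{lzero}. Hence $F^0$ has a zero with non-zero Jacobian at each point
\[\tau_j=1-\big(j+\tfrac12+4iu_0/\pi\big)^{-1}\qquad(j\in\Z).\]
In particular $\Theta^0[t^4]\neq0$ there. So we need $6\sigma+i/\theta\equiv\tau_j$ modulo $2$, together with $F^0(10\sigma+i/\theta)\neq0$.

For a given $j$, the first condition leaves three choices of $\sigma$ modulo $1$. The corresponding values of $\tau=10\sigma+i/\theta$ differ by multiples of $2/3$. Averaging over them retains only the terms of $\vartheta$ with $3\mid k$, so the three values of $F^0(\tau)$ sum to $3F^0(9\tau)$. With $n=j+\frac12\to\infty$, we have
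\[9\tau\equiv1-\frac{15}n+\frac{36iu_0}{\pi n^2}+O(n^{-3})\pmod2,\qquad\text{so that}\qquad(9\tau)'=\frac n{15}+\frac{4iu_0}{25\pi}+O(1/n).\]
Take $j\equiv0\pmod{15}$. If all three values vanished for every large $j$, then $F(u_0/25,\xi)$ would vanish at all the points $\xi=(j+\frac12)/15$. Averaging over $j$ modulo $15$, we would get
\[\sum_{\substack{k\geq1\text{ odd}\\k^2\equiv1\ (\mathrm{mod}\ 15)}}\pm\Big(1-\frac{2u_0k^2}{25}\Big)\e^{-u_0(k^2-1)/25}=0 .\]
This is impossible for $u_0\in[\frac12,\frac23]$. The term $k=1$ exceeds $0.9$, while the terms $k=11,19,29,\dots$ have moduli summing to less than $0.4$. So a suitable $\omega_0$ exists, and we choose $\theta_1$ larger than its first coordinate. The rest of the proof is unchanged.\qed

\end{document}
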